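\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\bo}{\mathcal{O}}
\newcommand{\gexp}{\mathtt{exp}}
\newcommand{\OUT}{\mathtt{OUT}}
\newcommand{\pos}{\mathtt{pos}}
\newcommand{\syma}{\mathtt{a}}
\newcommand{\ee}{\mathrm{e}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Tight Bounds for Accessing Generalized Straight-Line Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Navarro, Olivares, and Urbina recently showed how to balance a large class of Generalized Straight-Line Programs (GSLPs). They deduced that a text $T[1\dd n]$ given by an Iterated SLP (ISLP) of size $g$ can be accessed within $\bo(g)$ space in time $\bo(\log^2 n\log\log n)$, or $\bo(\log n)$ if the degree of the ISLP is bounded. We prove that every GSLP can be balanced, and in a stronger sense. We then show that ISLPs of bounded degree can be accessed in time $\bo(1+\log_\tau(n/g))$ within $\bo(g\tau)$ space, for any $\tau\ge2$. For arbitrary degree we obtain time $\bo(\log^2 n/\log\log n)$ within $\bo(g)$ space, and $\bo(\log^{3/2}n\sqrt{\log\log n})$ within $\bo(g\log n)$ space. Finally, we prove a cell-probe lower bound that matches the bounded-degree tradeoff all the way down to linear space. In particular, access within $\bo(g)$ space requires $\Omega(\log n)$ time even on plain SLPs that generate binary texts, for $n^\epsilon\le g\le n^{1-\epsilon}$. The best previous bound was $\Omega(\log n/\log\log n)$, and whether linear space allows sublogarithmic time was a long-standing open question.
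\end{abstract}

\section{Introduction}

A repetitive text can be described by a grammar much shorter than the text itself. To compute on the text without decompressing it, one needs a data structure about as small as the grammar that quickly returns any symbol $T[l]$. For a \emph{straight-line program (SLP)} of size $g$ generating $T[1\dd n]$, Bille et al.~\cite{BLR} obtained $\bo(\log n)$ time within $\bo(g)$ words. The same bound follows from the theorem of Ganardi, Je\.z, and Lohrey~\cite{GJL} that SLPs can be balanced at a constant-factor cost in size.

Navarro, Olivares, and Urbina~\cite{NOU} extended that theorem to \emph{Generalized SLPs (GSLPs)}, whose right-hand sides are printed by programs, under the hypothesis that no program prints a variable exactly once. Their main application is to \emph{Iterated SLPs (ISLPs)}~\cite{NU}, which have rules $A\to\prod_{i=k_1}^{k_2}B_1^{i^{c_1}}\cdots B_t^{i^{c_t}}$. ISLPs include run-length SLPs (RLSLPs), and can be smaller than the substring complexity measure $\delta$ by a factor $\Omega(\sqrt n)$. Within $\bo(g)$ space, they extract $\lambda$ symbols in time $\bo(\lambda+\log^2n\log\log n)$. The time becomes $\bo(\lambda+\log n)$ when the \emph{degree}, the largest $c_j$, is bounded.

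Faster access is possible with more space. Improving on Belazzougui et al.~\cite{BCPT}, Duyster and Kociumaka~\cite{DK} access RLSLPs over an alphabet of size $\sigma$ in time $\bo(1+\log_\tau R)$ within $\bo(g\tau)$ words, where
\[ R~=~\frac{n\log\sigma}{g\log n}. \]
Extending the $\Omega(\log n/\log\log n)$ bound of Verbin and Yu~\cite{VY}, they prove that this is optimal if $\tau\ge\log^\epsilon n$ and $g\ge\log^{2+\epsilon}n$. These lower bounds do not distinguish linear space from space $g\log^{\epsilon}n$. Duyster and Kociumaka single out the possibility of $o(\log n)$ time within $\bo(g)$ space as the most important open problem on grammar-compressed access; see also Boneh and Gawrychowski~\cite{BG}.

Our contributions are the following:
\begin{enumerate}
\item We balance every GSLP, with no hypothesis on what its programs print (Theorem~\ref{thm:bal}). Moreover, every variable, and not only the initial one, gets height logarithmic in its length.
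\item We access ISLPs of bounded degree in time $\bo(1+\log_\tau(n/g))$ within $\bo(g\tau)$ space (Theorem~\ref{thm:bounded}). To our knowledge, no sublogarithmic time was known for degree $1$ or more.
\item For arbitrary degree, we reduce the term $\log^2n\log\log n$ to $\log^2n/\log\log n$ within the same space, and to $\log^{3/2}n\sqrt{\log\log n}$ within $\bo(g\log n)$ space (Theorem~\ref{thm:any}).
\item We prove that deterministic access within $g\tau$ words takes $\Omega(\log_\tau R)$ probes for \emph{every} $\tau\ge2$ (Theorem~\ref{thm:lower}). This holds for SLPs if $g\ge n^\epsilon$, and for RLSLPs and ISLPs if $g\ge C\log n$, for a constant $C$. It answers the above question in the negative in these ranges, and shows that the $\bo(\log n)$ access times of \cite{BLR,GJL,NOU} are optimal for linear space.
\end{enumerate}
We do not obtain matching bounds for ISLPs of unbounded degree. We discuss that gap in the Conclusions.

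\section{Preliminaries}

\subsection{Grammars}

Texts are over the alphabet $[1\dd\sigma]$, with $2\le\sigma\le n$, and logarithms are in base 2 unless indicated. An SLP is an acyclic grammar with one rule per variable. Its size is the total length of its right-hand sides. We call its rules \emph{ordinary} and allow them any length, since making them binary only multiplies the size by a constant. We write $\gexp(A)$ for the string generated by $A$ and $|A|$ for its length. The leaves of the \emph{derivation tree} are the letters of $T$. Each node covers an interval of $T$, whose length is the \emph{length} of the node. An RLSLP may also have rules $A\to B^k$, of size 2.

\begin{definition}[\cite{NOU}]
A GSLP may also have \emph{special} rules $A\to x$, of size $|x|$, where $x$ is a program that prints a nonempty sequence $\OUT(x)$ of variables, none of which reaches $A$. The children of $A$ in the derivation tree are the elements of $\OUT(x)$.
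\end{definition}

As in ordinary rules, the name of a variable costs one unit. The programming language is any in which, given $x$ and a variable $B$, programs of size $\bo(|x|)$ can print the parts of $\OUT(x)$ before and after the first occurrence of $B$. In the usual languages, it suffices to run $x$ and filter its output.

\begin{definition}[\cite{NU,NOU}]
A $d$-ISLP is a GSLP whose special rules are \emph{iteration rules}
\[ A\to\prod_{i=k_1}^{k_2}B_1^{i^{c_1}}\cdots B_t^{i^{c_t}}, \qquad k_1,k_2\ge1,\quad 0\le c_j\le d, \]
of size $2t+2$, where $i$ decreases if $k_1>k_2$. We call the $i$-th factor \emph{block} $i$, and each $B_j^{i^{c_j}}$ a \emph{run}.
\end{definition}

An RLSLP of size $g$ is a $0$-ISLP of size at most $2g$. For an iteration rule with $k_1\le k_2$, we denote the number of blocks by $k=k_2-k_1+1$ and the largest $c_j$ by $d_A$. As in \cite{NOU}, we use the polynomials
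\[ f_r(i)=\sum_{j=1}^r|B_j|\,i^{c_j},\qquad f=f_t,\qquad f^+(i)=\sum_{j=k_1}^{i}f(j), \]
which give the lengths of a prefix of a block, of a block, and of a sequence of blocks. A rule with $k_1>k_2$ is the mirror image of one with $k_1<k_2$. It is handled by counting positions from the right, and we do not mention it again.

\subsection{Models of Computation}

Space is measured in words of $\Theta(\log n)$ bits, and every integer in a grammar fits in $\bo(1)$ words. Our upper bounds are for the RAM with multiplication and division, so arithmetic on $\bo(\log n)$-bit numbers takes constant time. Our structures for ISLPs can be built in time polynomial in $g$, $\tau$, and $\log n$; we do not optimize that cost. Our lower bound is for the deterministic \emph{cell-probe model}, where a query is charged only for the words it reads, and hence it also applies to the RAM.

\subsection{Contracting SLPs}

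Give each terminal of an SLP a positive integer weight, and give each variable the total weight of its expansion. The SLP is \emph{contracting} if every \emph{variable} in the right-hand side of any $A$ has at most half the weight of $A$. Terminals are exempt from this condition.

\begin{lemma}[{Ganardi~\cite[Thm.~1, for the weighted alphabets of Sec.~2]{Gan}}]\label{lem:gan}
For every SLP $H$ over a weighted alphabet there is a contracting SLP of size $\bo(|H|)$, with right-hand sides of constant length, in which every string derived by a variable of $H$ is derived by some variable.
\end{lemma}

\section{Balancing Every GSLP}

We start by removing the hypothesis from the balancing theorem of \cite{NOU}. Lemma~\ref{lem:gan} had already been extended to RLSLPs \cite{DK,CLG}.

\begin{theorem}\label{thm:bal}
Every GSLP $G$ has an equivalent GSLP $G'$ of size $\bo(|G|)$ whose ordinary rules have constant length and in which, whenever a node $Y$ of the derivation tree is four levels below a node $X$, it holds $|Y|\le|X|/2$. Thus every variable $A$ has height $\bo(1+\log|A|)$. If $G$ is a $d$-ISLP then so is $G'$, and each of its iteration rules has at least two blocks.
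\end{theorem}

\begin{proof}
Call a special variable $A\to x$ \emph{flat} if all its children have length at most $|A|/2$. If $A$ is not flat, it has a child $B$ with $|B|>|A|/2$, which must occur exactly once. We replace the rule by the ordinary rule $A\to A^-BA^+$. Here $A^-$ and $A^+$ are new special variables, called \emph{side} variables, that print the parts of $\OUT(x)$ around $B$. They are omitted if empty. Note that $|A^\pm|<|A|/2$.

The ordinary rules now form an SLP $H$ whose terminals are the letters and the flat and side variables. We weigh each terminal by its length and apply Lemma~\ref{lem:gan}. Each variable of $H$ keeps its name and receives a copy of the rule of an equivalent new variable. Adding back the special rules gives $G'$, of size $\bo(|G|)$. It is acyclic because each variable of $H$ derives the same string over the terminals of $H$ as before.

Call an edge of the derivation tree \emph{halving} if the child has at most half the length of the parent. Edges between ordinary variables are halving, and so are edges leaving flat variables. We claim that a path of two edges starting at a variable $X$ of $G$ contains a halving edge. The only case not yet covered is that $X$ is ordinary and its child is a side variable $A^\pm$. Since $A^\pm$ occurs in $H$ only in the rule of $A$, it holds $|X|\ge|A|>2|A^\pm|$, which proves the claim.

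Now consider any path of four edges. If neither of the first two is halving, then one of the first two nodes is a side variable. Its children are variables of $G$, so the claim gives a halving edge.

If $G$ is a $d$-ISLP, we first rewrite each rule with $k_1=k_2$ as an ordinary rule on its $t$ runs. Each run of two or more copies becomes an iteration rule of degree 0. Then all iteration rules have at least two blocks, so they are flat and no side variable is created.
\end{proof}

In the next two sections we assume that Theorem~\ref{thm:bal} has been applied and that unreachable variables have been removed. Every iteration rule then satisfies $k_2\ge k\ge 2$ and $k_2^{d_A}\le n$. In particular, we may assume $d\le\log n$.

\section{Accessing ISLPs of Bounded Degree}

We will prove the following result.

\begin{theorem}\label{thm:bounded}
Let $T[1\dd n]$ be generated by a $d$-ISLP of size $g\le n$, with $d=\bo(1)$. For every $\tau\ge2$ there is a data structure of size $\bo(g\tau)$ that returns any $T[l]$ in time $\bo(1+\log_\tau(n/g))$.
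\end{theorem}

We may assume that $\tau\le n$ is an integer. It is enough to achieve space $\bo(g\tau^{d+5})$, because we can then replace $\tau$ by $\max(2,\lfloor\tau^{1/(d+5)}\rfloor)$.

\subsection{Searching with Parametric Lengths}

The boundaries between the runs of a block move with $i$, and we cannot afford one search structure per block. We therefore need a biased search, in the spirit of \cite{Meh,BLR}, in which the lengths are only known at query time.

Fix a constant $\nu$ and vectors $v_1,\dots,v_t\in\mathbb{N}^\nu$. A query supplies $\alpha\in\mathbb{N}^\nu$, which gives item $j$ the length $\langle\alpha,v_j\rangle$. All entries are $n^{\bo(1)}$. For an interval $J$ of items, let $\|J\|$ be its total length and $S_c(J)$ the sum of the $c$-th coordinates of its vectors. Both are obtained in constant time from prefix sums. A \emph{window} of an ordered tree is a sequence of consecutive children of one node.

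\begin{lemma}\label{lem:mix}
There are an ordered tree with leaves $1,\dots,t$ and a data structure of size $\bo(t\tau^{\nu+3})$, both independent of $\alpha$, such that for every $\alpha$:
\begin{enumerate}
\item[(a)] each internal node other than the root has at most $1/\tau$ times the length of its parent;
\item[(b)] given a window $J$ and $1\le y\le\|J\|$, the child $Y$ that contains position $y$ of $J$ is found in time $\bo(1+\log_\tau(\|J\|/\|Y\|))$.
\end{enumerate}
Hence the item $r$ containing a given position is found in time $\bo(1+\log_\tau(\|[1\dd t]\|/\langle\alpha,v_r\rangle))$.
\end{lemma}

\begin{proof}
The root is $[1\dd t]$. To split a node $I$ with at least two items, we mark its first item. For each $c$ with $S_c(I)>0$ and each $h\in[1\dd\tau]$, we also mark the first item at which the prefix sum of coordinate $c$ within $I$ reaches $hS_c(I)/\tau$. The children of $I$ are the marked items and the maximal unmarked intervals. An unmarked interval $J$ has $S_c(J)\le S_c(I)/\tau$ for all $c$, which gives (a). There are fewer than $t$ internal nodes, each with $\bo(\tau)$ children, and so there are $\bo(t\tau^2)$ windows.

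Consider a window $J=Y_1\cdots Y_m$. Let $s_c(u)=S_c(Y_1\cdots Y_u)/S_c(J)$, or $0$ if $S_c(J)=0$. These values do not depend on the query. Put $p_c=\alpha_cS_c(J)/\|J\|$ and $z=y/\|J\|$. Then
\[ \phi(u)~=~\sum_cp_cs_c(u)~=~\|Y_1\cdots Y_u\|/\|J\|, \]
and we seek the $u$ with $\phi(u-1)<z\le\phi(u)$.

Let $K=(2\nu+1)\tau$. Round $p_c$ and $z$ down to multiples $\tilde p_c$ and $\tilde z$ of $1/K$, and define $\tilde\phi$ using the $\tilde p_c$. Since $\tilde\phi\le\phi\le\tilde\phi+\nu/K$, the answer satisfies
\[ \tilde\phi(u-1)<\tilde z+1/K\qquad\text{and}\qquad\tilde\phi(u)\ge\tilde z-\nu/K. \]
For each window and each of the $(K+1)^{\nu+1}$ rounded tuples, we store the first and last indices $u_1$ and $u_2$ that satisfy both inequalities. A query tests $Y_{u_1}$ and $Y_{u_2}$ exactly. If both tests fail, it continues on the window strictly between them, whose relative length is
\[ \phi(u_2-1)-\phi(u_1)~\le~\tilde\phi(u_2-1)+\nu/K-\tilde\phi(u_1)~<~(2\nu+1)/K~=~1/\tau. \]
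This proves (b). For the last claim we apply (b) from the root downwards. The logarithms telescope, and (a) bounds the number of nodes visited.
\end{proof}

\subsection{Navigating Iteration Rules}

For each iteration rule we apply Lemma~\ref{lem:mix} with $\nu=d+1$, where $v_j$ has $|B_j|$ in coordinate $c_j$ and zeros elsewhere. With $\alpha=(1,i,\dots,i^d)$, the item lengths are those of the runs of block $i$.

We use these trees to refine the derivation tree. The children of an iteration variable are now its blocks. Each block is the root of a copy of the tree of Lemma~\ref{lem:mix}, whose leaves are the runs. The children of a run are its copies of $B_j$. The \emph{refined tree} is not stored, but any of its nodes can be described in $\bo(1)$ words.

\begin{lemma}\label{lem:step}
Within $\bo(g\tau^{d+5})$ space we can support the following \emph{step}. Given a window of the refined tree, of total length $W$, and a position in it, find the child $Y$ containing that position, and its offset, in time $\bo(1+\log_\tau(W/|Y|))$.
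\end{lemma}

\begin{proof}
Ordinary variables have $\bo(1)$ children, runs need one division, and nodes inside a block use Lemma~\ref{lem:mix}(b). It remains to search a window of $k'$ blocks, say $a+1,\dots,a+k'$. We store the $\bo(1)$ coefficients of $f^+$, and view $f$ and $f^+$ as polynomials defined also beyond $k_2$. Since $f$ has nonnegative coefficients, it is nondecreasing, and $f(\theta x)\le\theta^df(x)$ for $\theta\ge1$ and $x\ge0$.

We maintain a power $h$ of $\tau$ such that the desired block is among $a+1,\dots,a+\tau h$, starting with the least $h$ such that $\tau h\ge k'$. Cut those blocks into $\tau$ groups of $h$. The length of group $x\in[0\dd\tau-1]$ is
\[ H(x)~=~\sum_{j=1}^hf(a+xh+j)~=~f^+(a+(x+1)h)-f^+(a+xh). \]
This is a polynomial in $x$ of degree at most $d$. Its coefficients are nonnegative integers by the first expression, and are computed in constant time by the second. Taking them as $\alpha$, we find the right group with a single shared instance of Lemma~\ref{lem:mix}, built on the $\tau$ vectors $(1,x,\dots,x^d)$. This takes constant time, because group $0$ is the shortest and
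\[ \sum_{j=1}^{\tau h}f(a+j)~\le~\tau\sum_{j=1}^hf(a+\tau j)~\le~\tau^{d+1}H(0). \]
We then set $a\gets a+xh$ and $h\gets h/\tau$, and repeat until the group is a single block. The total time is $\bo(1+\log_\tau k')$.

Finally, at least $k'/2$ blocks of the window have an index that is at least half the last index. Each of them has length at least $2^{-d}|Y|$. Thus $k'\le2^{d+1}W/|Y|$.
\end{proof}

\subsection{Direct Access}

One step per level is still too slow, because a step may shrink the length by less than a factor $\tau$. As Duyster and Kociumaka~\cite{DK} do for RLSLPs, we precompute the long nodes below each variable.

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
By Theorem~\ref{thm:bal} and Lemma~\ref{lem:mix}(a), there is a constant $\kappa$ such that lengths at least halve every $\kappa$ levels of the refined tree. In the subtree of a variable $A$, each position then lies in at most $\kappa$ nodes with length in $(|A|/2^{j+1},|A|/2^j]$. So there are at most $\kappa2^{j+1}$ such nodes. Adding over $j$, only $\bo(\theta)$ nodes of the subtree are longer than $|A|/\theta$, for any $\theta\ge1$.

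For each variable $A$, call a node of its subtree \emph{long} if its length exceeds $|A|/\tau$. The endpoints of the long nodes cut $\gexp(A)$ into $\bo(\tau)$ \emph{pieces}. For each piece we store the deepest long node containing it, with its offset. We index the pieces using Lemma~\ref{lem:mix} with $\nu=1$. This takes $\bo(\tau^5)$ words per variable.

To \emph{jump} from $A$ towards a position, we find its piece and the stored node $X$. If $X$ is a letter, then $|A|<\tau$ and we have finished in constant time. Otherwise we make steps from $X$ until we reach a variable or a letter $B$. The first step reaches a node $Y$ that is not long, so no cut falls inside $Y$. Hence the piece has length at least $|Y|\ge|B|$, and it was found in time $\bo(1+\log_\tau(|A|/|B|))$. The steps obey the same bound, since all but $\bo(1)$ of them shrink the length by a factor $\tau$. As $|B|\le|A|/\tau$, the costs of successive jumps telescope, and we access $\gexp(A)$ in time $\bo(1+\log_\tau|A|)$.

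It remains to reach a variable of length at most $n/g$. We may assume $2\le g<n$. Cut $T$ into \emph{buckets} of length $\lceil n/g\rceil$, and also at the endpoints of the $\bo(g)$ nodes longer than $n/g$. This gives $\bo(g)$ pieces. The pieces of each bucket are indexed with Lemma~\ref{lem:mix}, so we find the piece of $l$ in time $\bo(1+\log_\tau(n/g))$.

Each piece stores the deepest node longer than $n/g$ that contains it, and the window of its children that meet the piece. These children have length at most $n/g$, so the window has length at most $3\lceil n/g\rceil$. We make a step in this window, continue stepping to the next variable or letter, and finish with jumps. Each of these phases takes time $\bo(1+\log_\tau(n/g))$.
\end{proof}

\section{Accessing ISLPs of Arbitrary Degree}

The tables of the previous section are exponential in $d$. For large degrees we use binary searches, and speed up the evaluation of the polynomials instead.

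\begin{theorem}\label{thm:any}
Let $T[1\dd n]$ be generated by a $d$-ISLP of size $g$, and let $\mu=\min(d+1,\log n/\log\log n)$. Any substring of length $\lambda$ can be extracted, using $\bo(\log n)$ words of working space,
\begin{enumerate}
\item[(i)] in time $\bo(\lambda+\mu\log n)\subseteq\bo(\lambda+\log^2n/\log\log n)$, with a data structure of size $\bo(g)$;
\item[(ii)] in time $\bo(\lambda+\log^{3/2}n\sqrt{\log\log n})$, with a data structure of size $\bo(g\log n)$.
\end{enumerate}
\end{theorem}

For $d=\bo(\log n/\log\log n)$, part (i) equals the bound stated in \cite{NOU}; the gain is for larger degrees. We first give two lemmas on evaluation.

\subsection{Evaluating the Polynomials in Linear Space}

A rule may have far fewer runs than its degree, so we cannot store the coefficients of $f^+$. We rebuild them with one convolution each time the rule is visited.

\begin{lemma}\label{lem:eval}
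With $\bo(t)$ words per iteration rule, any $f_r(i)$ or $f^+(i)$ with $k_1\le i\le k_2$ can be computed in time $\bo(\mu)$. This requires a setup of time $\bo(\mu\log k)$ per visit to the rule, and one of time $\bo(\mu\log n)$ per query.
\end{lemma}

\begin{proof}
We may assume $1\le d\le\log n$. Let $K=\lceil d^{1/3}\rceil$.

If $k\le K$, we store $f_r(i)$ for every block $i$ and every multiple $r$ of $k$, in at most $t$ words. Any $f_r(i)$ is obtained by adding fewer than $k$ terms, each computed by repeated squaring. Any $f^+(i)$ is a sum of at most $k$ such values. The time is $\bo(K^2\log(d+1))\subseteq\bo(\mu)$.

If $k>K$, then $k_2^{d_A}\le n$ gives $d_A\le\min(d,\log n/\log(K+1))=\bo(\mu)$. We store the coefficients of $f_r$ for every multiple $r$ of $d_A+1$, in at most $t$ words; this is a variant of the chunks of \cite{NOU}. The coefficients of any $f_r$ are then recovered, and $f_r(i)$ is evaluated, in time $\bo(d_A+1)$.

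Write $f(x)=\sum_ca_cx^c$ and $\Phi(x)=\sum_{j=1}^xf(j)$, so that $f^+(i)=\Phi(i)-\Phi(k_1-1)$. Define $\beta_j$ by $z/(1-\ee^{-z})=\sum_j\beta_jz^j$. Comparing coefficients in $\sum_{j=1}^x\ee^{jz}=(\ee^{xz}-1)/(1-\ee^{-z})$ gives
\begin{equation}\label{eq:faul}
\Phi(x)~=~\sum_{m=1}^{d_A+1}\frac{x^m}{m!}\sum_{c=m-1}^{d_A}(a_c\,c!)\,\beta_{c+1-m}.
\end{equation}
It holds $|\beta_j|\le1$, and $j!\beta_j$ is a Bernoulli number, whose denominator divides $(j+1)!$. Let $E=\bo(\mu)$ be the largest $d_A$ among the rules with $k>K$. Then $(E+1)!$ has $\bo(\log n)$ bits, and so do the integers $(E+1)!^2\beta_j$ for $j\le E$. We compute them once per query, by power series division, in time $\bo(1+E^2)\subseteq\bo(\mu\log n)$.

After this scaling, the inner sums of Eq.~\eqref{eq:faul} form a convolution of two sequences of $d_A+1$ integers of $\bo(\log n)$ bits. We compute it with a fast Fourier transform modulo $2^N+1$, where $N=\Theta(\log n)$ is a large enough power of two. In this ring $2$ is a principal $2N$-th root of unity \cite{SS}, and each operation takes constant time. The convolution thus takes time $\bo((d_A+1)\log(d_A+2))$, which is $\bo(\mu\log k)$ because $k>d^{1/3}$. We now have the integer coefficients of $(E+1)!^3\,\Phi$, and Horner's rule gives $f^+(i)$ in time $\bo(d_A+1)$.
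\end{proof}

\subsection{Evaluating the Polynomials with Residues}

With more space we can avoid reading all the coefficients. Tabulating a polynomial modulo small primes is an idea of Kedlaya and Umans~\cite{KU}. We use prime powers, chosen so that each table entry fills a word.

\begin{lemma}\label{lem:crt}
Let $P$ be a polynomial of degree $\Delta$ with integer coefficients of $\bo(\log n)$ bits, and let $k_2\ge2$ satisfy $k_2^\Delta\le n^{\bo(1)}$. With $\bo(\log n)$ words, any $P(i)$ with $0\le i\le k_2$ can be computed in time $\bo(\sqrt{\log n\log\log n})$.
\end{lemma}

\begin{proof}
Let $w=\lceil\log n\rceil$ and $s=\lceil\sqrt{w/\log w}\rceil$. The target time is $\bo(s\log w)$, so Horner's rule suffices if $\Delta\le s\log w$. Otherwise $\log k_2=\bo(s)$.

Choose $\Theta(s)$ primes between $s$ and $\bo(s\log s)$ such that the product of their $s$-th powers exceeds $2|P(i)|$ for all $0\le i\le k_2$. This is possible because $s^2\log s=\Theta(w)$, and the product has $\bo(w)$ bits. For each chosen prime $p$ and each $a\in[0\dd p-1]$, we store the polynomial $Q(y)=P(a+py)\bmod p^s$. The coefficient of $y^j$ in $P(a+py)$ is divisible by $p^j$, so $Q$ has degree less than $s$. We pack its coefficients in slots of $b=\bo(s\log w)$ bits, where $2^b>\max(p^s,k_2)$. Each $Q$ takes $\bo(w)$ bits, and there are $\bo(s^2\log s)=\bo(w)$ of them.

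Given $i=a+py$, we evaluate $Q(y)$ with Estrin's pairing scheme. After $r$ rounds, the slots have $2^rb$ bits. Each holds $\sum_{j<2^r}q_jy^j$ for a group of consecutive coefficients $q_j$ of $Q$, a value that fits because $q_j,y<2^b$. The next round adds to each even slot $y^{2^r}$ times the following slot. This is done for all slots at once with a stored mask and $\bo(1)$ operations. After $\lceil\log s\rceil$ rounds we know $P(i)\bmod p^s$. Doing this for all the primes takes time $\bo(s\log w)$. Chinese remaindering with precomputed constants then gives $P(i)$ in time $\bo(s)$.
\end{proof}

\subsection{Extracting Substrings}

\begin{proof}[Proof of Theorem~\ref{thm:any}]
We descend the derivation tree, of height $\bo(\log n)$, to the first position of the substring. Suppose the descent goes from an iteration variable $A$ to a copy of $B_r$.

We find the block by binary search on $f^+$, with $\bo(\log k)$ evaluations. Note that $2\le k\le|A|/|B_r|$. We find the run with a binary search tree on $[1\dd t]$, in which each node is a median of its range for the fixed weights $|B_j|$ \cite{Meh}. Visiting node $j$ takes the two evaluations $f_{j-1}(i)$ and $f_j(i)$. Node $r$ has depth at most $\log(\sum_j|B_j|/|B_r|)\le\log(|A|/|B_r|)$. A division then finds the copy of $B_r$. The whole descent therefore makes $\bo(\log n)$ evaluations, and the values $\log k$ add up to at most $\log n$.

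For (i), Lemma~\ref{lem:eval} gives time $\bo(\mu\log n)$ for the descent. For (ii), rules with $k\le\log n$ store all the values $f_r(i)$ and $f^+(i)$. The other rules have $d_A\le\log n/\log\log n$. Their polynomials $f_1,\dots,f_t$ and $(d_A+1)!\,f^+$ thus have integer coefficients of $\bo(\log n)$ bits, and we apply Lemma~\ref{lem:crt} to each of them.

As in \cite{NOU}, we output the substring by continuing a left-to-right traversal of the derivation tree. Unary paths have constant length, so we visit $\bo(\lambda+\log n)$ nodes. On entering a run we compute $i^{c_j}$, in constant time if $i=1$ and by repeated squaring otherwise. If the run lies inside the substring, this cost is $\bo(i^{c_j})$ and is charged to its children. There are only $\bo(\log n)$ other runs, and each costs $\bo(\log(d+2))$.
\end{proof}

\section{A Matching Lower Bound}

We now prove that the dependence on $\tau$ in Theorem~\ref{thm:bounded} cannot be improved, even for $\tau=\bo(1)$.

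\begin{theorem}\label{thm:lower}
There is a constant $C$ such that the following holds for every constant $\epsilon>0$ and all large $n$. Let $2\le\sigma\le n$, $C\log n\le g\le n$, $\tau\ge2$, and $R=n\log\sigma/(g\log n)\ge2$. Suppose a data structure of $g\tau$ words supports access to every text in $[1\dd\sigma]^n$ generated by an RLSLP of size at most $g$. Then its worst-case number of probes is $\Omega(\log_\tau R)$. If $g\ge n^\epsilon$, the same holds for plain SLPs.
\end{theorem}

We use cell sampling \cite{PTW,Lar}: a small random part of the memory answers many queries, and these must not reveal more bits than that part holds. As in \cite{VY,DK}, text positions encode choices made along a layered grammar. Those works reduce from set disjointness, and their rules carry far fewer than $\log n$ bits each, which costs a factor $\log\log n$ at linear space. Our rules carry $\Theta(\log n)$ bits each. Further, we interleave them with expanders, so that every large set of queries reveals a constant fraction of those bits.

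\subsection{The Hard Texts}

We may assume $\epsilon\le1/20$. Let $L=\lfloor\eta\log R\rfloor$, where $\eta>0$ is a small constant depending on $\epsilon$. Since $R\le n$, it holds $2^L\le n^\eta$. At least one probe is always needed, so we may assume $L\ge16$ and $\tau\le R$. Let $m$ be the largest perfect square not exceeding $g/(C_0L)$, for a large constant $C_0\le C$. Then $mL=\Theta(g)$. We call the elements of $V=[0\dd m-1]$ \emph{vertices}.

For an absolute constant $D$, there are permutations $E_0,\dots,E_{D-1}$ of $V$ whose average permutation matrix has norm at most $1/64$ on the vectors orthogonal to the constants. Indeed, for every square $m$ the Margulis--Gabber--Galil graph is given by 8 permutations and has norm at most $5\sqrt2/8$ on those vectors \cite[Thm.~8.2]{HLW}. We take a constant power of it.

The bottom of the grammar consists of fixed strings that can be nearly identified from a small fraction of their symbols.

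\begin{lemma}\label{lem:leaves}
There are positive integers $q,\ell,\Lambda$ and $Z\ge\ell+L(q-1)$, with $q=1$ if $g\ge n^\epsilon$, and strings $X_u\in[1\dd\sigma]^Z$ for $u\in V$, all derived by one SLP of size $\bo(m+\log n)$, such that:
\begin{enumerate}
\item[(a)] $m(2D)^L(Z+q)\le n$;
\item[(b)] for every $Y\subseteq[1\dd\ell]$ with $|Y|\ge2^{-L}\ell$ and all symbols $(a_y)_{y\in Y}$, at most $\Lambda$ pairs $(u,s)\in V\times[0\dd L(q-1)]$ satisfy $X_u[y+s]=a_y$ for all $y\in Y$;
\item[(c)] $(2D)^{2L}\Lambda^2\le mq/n^{\epsilon/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Case $g\ge n^\epsilon$.} Let $q=1$, $h=\lceil2\log n/\log\sigma\rceil\le3\log n/\log\sigma$, and $\ell=Z=2^Lh$. For small $\eta$ it holds $(4D)^L\le R$. The left side of (a) is then at most $6m(4D)^L\log n/\log\sigma\le6mn/g\le n$.

Since $m=\Omega(n^\epsilon/\log n)$ and $\ell=\bo(n^\eta\log n)$, it holds $\ell\le m\le n$. Choose $\lfloor m/\ell\rfloor$ independent random strings of length $\ell$. As $\sigma^h\ge n^2$, the probability that some $h+3$ of them agree on some $h$ positions is at most
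\[ n^{h+3}\cdot n^h\cdot\sigma^{-h(h+2)}~\le~1/n. \]
Fix a choice where this does not happen, and assign the strings evenly to the vertices. Each string is assigned to at most $2\ell$ vertices, and their total length is at most $m$. Thus (b) holds with $\Lambda=2\ell(h+2)=\bo(n^\eta\log^2n)$, and (c) follows for small $\eta$.

\emph{Case $g<n^\epsilon$.} Let $\ell=q=\lfloor\sqrt n\rfloor$, and let $Z$ be the least power of two that is at least $(L+1)q$. Since $m\le n^{1/20}$, (a) holds for small $\eta$.

Identify two letters with $\pm1$, and let every $X_u$ be the Rudin--Shapiro word $X$ of length $Z$ \cite{Rud}. That is, $X=P_{\log Z}$, where $P_0=Q_0=+1$, $P_{j+1}=P_jQ_j$, $Q_{j+1}=P_j\overline{Q_j}$, and the bar flips all signs. Four variables per level give an SLP of size $\bo(\log n)$. View these words as polynomials. The parallelogram law gives, by induction, $|P_j(z)|^2+|Q_j(z)|^2=2^{j+1}$ for $|z|=1$. Hence $X(z)=\sum_iX[i]z^i$ satisfies $|X(z)|^2\le2Z$ on the unit circle.

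For (b) we may assume $a_y=\pm1$. If the shift $s$ matches, then the coefficient of $z^s$ in $X(z)\sum_{y\in Y}a_yz^{-y}$ is $|Y|$. By Parseval's identity, the squares of all the coefficients add up to at most $2Z|Y|$. So at most $2Z/|Y|\le4(L+1)2^L$ shifts match, and (b) holds with $\Lambda=4m(L+1)2^L$. Finally, $(2D)^{2L}\Lambda^2\le m\cdot n^{1/20+\bo(\eta)}$, which gives (c).
\end{proof}

An \emph{instance} consists of a permutation $\pi_j$ of $V$ and a function $r_j:V\to[0\dd q-1]$ for each \emph{level} $j\in[1\dd L]$. There are $(m!\,q^m)^L$ instances. Fix a letter $\syma$. The grammar of an instance has the rules
\begin{align*}
A_{j-1,u}&~\to~B_{j,u}\;\syma^{q-1-r_j(u)}\;B_{j,\pi_j(u)}\;\syma^{r_j(u)},\\
B_{j,u}&~\to~A_{j,E_0(u)}\cdots A_{j,E_{D-1}(u)},\\
A_{L,u}&~\to~X_u,
\end{align*}
where $X_u$ stands for its variable in the SLP of Lemma~\ref{lem:leaves}. The length $N_j=|A_{j,u}|$ depends only on $j$, since $N_L=Z$ and $N_{j-1}=2DN_j+q-1$. In particular, $N_0\le(2D)^L(Z+q)$.

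The text $T$ is $\gexp(A_{0,0})\cdots\gexp(A_{0,m-1})$, padded with $\syma$'s to length $n$. This is possible by Lemma~\ref{lem:leaves}(a), and the padding takes $\bo(\log n)$ ordinary rules. The grammar has size $\bo(mL+\log n)$, which is at most $g$ if $C_0$ and $C$ are large. It is an RLSLP, and it is an SLP when $q=1$.

A \emph{path} is a tuple $\omega=(u_0;b_1,e_1,\dots,b_L,e_L)$ with $u_0\in V$, $b_j\in\{0,1\}$, and $e_j\in[0\dd D-1]$. In a given instance, it visits the \emph{states} $(u_j,s_j)$ defined by $s_0=0$ and
\begin{equation}\label{eq:state}
u_j=E_{e_j}\bigl(\pi_j^{b_j}(u_{j-1})\bigr),\qquad s_j=s_{j-1}+b_j\,r_j(u_{j-1}).
\end{equation}
Let $\pos(\omega)=u_0N_0+\sum_j\bigl(b_j(DN_j+q-1)+e_jN_j\bigr)$, which does not depend on the instance. Following $\omega$ down the derivation tree leads to a copy of $X_{u_L}$ preceded by exactly $\pos(\omega)-s_L$ symbols. Therefore,
\begin{equation}\label{eq:query}
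T[\pos(\omega)+y]~=~X_{u_L}[y+s_L]\qquad\text{for all }y\in[1\dd\ell].
\end{equation}

\subsection{Large Sets of Paths Branch Often}

Fix an instance and a set $\mathcal{P}$ of paths. A vertex $u$ \emph{splits at level} $j$ if two paths of $\mathcal{P}$ agree in all entries before $b_j$, differ in $b_j$, and have $u_{j-1}=u$. A level is \emph{rich} if at least $m/64$ vertices split at it, and \emph{poor} otherwise.

\begin{lemma}\label{lem:branch}
If $\mathcal{P}$ contains more than a fraction $2^{1-L/4}$ of all the paths, then at least $L/2$ levels are rich.
\end{lemma}

\begin{proof}
Suppose that more than $L/2$ levels are poor, and let $U_j$ be the set of vertices that split at level $j$. Then every path satisfies at least one of the following:
\begin{enumerate}
\item $u_{j-1}\in U_j$ for at least $L/4$ poor levels $j$;
\item $u_{j-1}\notin U_j$ for at least $L/4$ levels $j$.
\end{enumerate}
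We show that, in each case, a uniformly random path satisfies the condition and lies in $\mathcal{P}$ with probability at most $2^{-L/4}$. This contradicts the hypothesis.

For the first case we use the standard argument for walks on expanders \cite{HLW}. The vertex $u_0$ is uniform. The transition from $u_{j-1}$ to $u_j$ is a doubly stochastic step, which applies $\pi_j$ with probability $1/2$, followed by a step of the expander. Hence the transition matrix $\Gamma$ over one or more levels is doubly stochastic, and differs from the matrix with all entries $1/m$ by a matrix of norm at most $1/64$. If $\Pi$ and $\Pi'$ are coordinate projections onto sets of at most $m/64$ vertices, it follows that $\|\Pi\Gamma\Pi'\|\le1/64+1/64$. So the probability that $u_{j-1}\in U_j$ at $h$ given poor levels is at most $\frac1{64}\cdot32^{-(h-1)}\le32^{-h}$. A union bound over at most $2^L$ sets of $h=\lceil L/4\rceil$ levels gives $2^{-L/4}$.

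For the second case we reveal the entries of the path in order. Whenever $u_{j-1}\notin U_j$, at most one value of $b_j$ lets the current prefix be extended to a path of $\mathcal{P}$. The bit $b_j$ is uniform and independent of that prefix. The probability of passing at least $L/4$ such tests is thus at most $2^{-L/4}$.
\end{proof}

\subsection{The Encoding Argument}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let the structure have $M=\lfloor g\tau\rfloor\le n^2$ words and make at most $t_q$ probes. Put $M'=\lfloor\xi mL\rfloor=\Theta(g)$, for a small constant $\xi>0$. If $t_q>M'/2$, then $t_q=\Omega(\log n)$ and we are done. So assume $t_q\le M'/2$, and let $\rho=(M'/2M)^{t_q}$. We will prove that
\begin{equation}\label{eq:rho}
\rho~<~2^{2-L/4}.
\end{equation}
This gives $t_q\log(2M/M')>L/4-2\ge L/8$. Since $M/M'=\bo(\tau)$, the theorem follows.

Assume that Eq.~\eqref{eq:rho} fails. We describe every instance in a way that admits fewer descriptions than there are instances.

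\paragraph{The sample.}
Fix an instance. A pair $(\omega,y)$, with $y\in[1\dd\ell]$, \emph{survives} a set of words if the query for $T[\pos(\omega)+y]$ probes only those words. It survives a random set of $M'$ words with probability at least $\prod_{i<t_q}\frac{M'-i}{M-i}\ge\rho$. Hence there is a set of $M'$ words, the \emph{sample}, that at least a fraction $\rho$ of the pairs survive.

Let $\mathcal{P}$ be the set of paths $\omega$ for which at least $2^{-L}\ell$ pairs $(\omega,y)$ survive. It contains a fraction at least $\rho-2^{-L}>2^{1-L/4}$ of all the paths. By Lemma~\ref{lem:branch}, we can choose $L'=\lceil L/2\rceil$ rich levels.

From the addresses and contents of the sample alone, a decoder can simulate all the queries, and learn which pairs survive and what their answers are. By Eq.~\eqref{eq:query} and Lemma~\ref{lem:leaves}(b), it obtains for each $\omega\in\mathcal{P}$ a sorted list of at most $\Lambda$ pairs that contains the final state $(u_L,s_L)$ of $\omega$.

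\paragraph{Witnesses.}
Let $u$ split at level $j$. A \emph{witness} for $u$ consists of two paths that show this, the one with $b_j=0$ first, and the indices of their final states in their lists. The two paths share $u_0$. By Lemma~\ref{lem:leaves}(c), the number of possible witnesses is at most
\[ m\,(2D)^{2L}\Lambda^2~\le~m^2q/n^{\epsilon/2}. \]

Suppose the decoder already knows $\pi_{j'}$ and $r_{j'}$ for all $j'>j$. The transitions in Eq.~\eqref{eq:state} are invertible. So, starting from the two final states, the decoder can undo levels $L,\dots,j+1$ and then the permutation $E_{e_j}$ of each path. It obtains
\[ (u,\,s_{j-1})\qquad\text{and}\qquad(\pi_j(u),\,s_{j-1}+r_j(u)), \]
with the same $s_{j-1}$, because the paths agree before $b_j$. Thus it learns $u$, $\pi_j(u)$, and $r_j(u)$, without knowing anything about the earlier levels.

\paragraph{Counting.}
Let $p=\lceil m/64\rceil$. The description of the instance consists of:
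\begin{enumerate}
\item the sample, for which there are $n^{\bo(M')}$ choices;
\item the $L'$ chosen levels, with at most $2^L$ choices;
\item for each chosen level, an unordered set of witnesses for $p$ distinct vertices, with at most $(64\ee\,mq/n^{\epsilon/2})^p$ choices, by the bound $\binom{a}{p}\le(\ee a/p)^p$;
\item for each chosen level, the values of $\pi_j$ and $r_j$ on the other vertices, with $(m-p)!\,q^{m-p}$ choices;
\item for each remaining level, all of $\pi_j$ and $r_j$, with $m!\,q^m$ choices.
\end{enumerate}
The decoder recovers the instance by processing the levels from $L$ down to $1$. Since $m!/(m-p)!\ge(m!)^{p/m}\ge(m/\ee)^p$, the count in point 4 is at most $m!\,q^m(\ee/(mq))^p$. For large $n$, the number of descriptions divided by the number of instances is therefore at most
\[ n^{\bo(M')}\cdot2^L\cdot\bigl(64\ee^2\,n^{-\epsilon/2}\bigr)^{pL'}~\le~n^{\bo(M')}\cdot n^{-\epsilon pL'/4}~\le~n^{\bo(\xi mL)-\epsilon mL/512}. \]
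This is less than 1 if $\xi$ is small enough, a contradiction.
\end{proof}

We now compare with the upper bounds. If $\sigma\ge n^\epsilon$ or $g\le n/\log^{1+\epsilon}n$, then $1+\log_\tau R=\Theta(1+\log_\tau(n/g))$. Since RLSLPs are $0$-ISLPs, Theorems~\ref{thm:bounded} and~\ref{thm:lower} give the following.

\begin{corollary}
Fix $d\ge0$ and $\epsilon>0$. Let $2C\log n\le g\le n$, and assume $\sigma\ge n^\epsilon$ or $g\le n/\log^{1+\epsilon}n$. For every $\tau\ge2$, the optimal time to access $d$-ISLPs of size $g$ within $\bo(g\tau)$ space is $\Theta(1+\log_\tau(n/g))$.
\end{corollary}

Together with the upper bound of Duyster and Kociumaka~\cite{DK}, Theorem~\ref{thm:lower} also settles the simpler grammars on every alphabet.

\begin{corollary}
For every $\tau\ge2$ and $R\ge2$, the optimal access time within $\bo(g\tau)$ space is $\Theta(1+\log_\tau R)$, both for RLSLPs of size $g\ge C\log n$ and for SLPs of size $g\ge n^\epsilon$. In particular, it is $\Theta(\log n)$ for SLPs within $\bo(g)$ space when $n^\epsilon\le g\le n^{1-\epsilon}$, even if $\sigma=2$.
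\end{corollary}

\section{Conclusions}

We have shown that all GSLPs can be balanced, and have determined the time--space tradeoff for accessing ISLPs of bounded degree. On all but the extreme ranges of parameters it is the tradeoff of run-length grammars, so iteration rules of bounded degree add compression power at no asymptotic cost in access time. The lower bound shows that logarithmic time is unavoidable within linear space, already for plain SLPs.

The main remaining question concerns ISLPs of unbounded degree, where the optimal time within $\bo(g)$ space lies between $\Omega(\log n)$ and $\bo(\log^2n/\log\log n)$. We have not been able to close this gap. The obstacle for our algorithms is that a descent may cross about $\log n/\log\log n$ rules, and in each it needs the exact value of a polynomial with about as many word-sized coefficients. Lemma~\ref{lem:crt} avoids reading all those coefficients, but uses superlinear space. On the other side, the cell sampling argument cannot give more than $\Omega(\log n)$, since there are only $n$ queries.

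A second question concerns plain SLPs with $g=n^{o(1)}$. Such a grammar fits in $o(g)$ words, so linear space is already redundant, and our hard instances need run-length rules in that range. It also remains to extend Theorem~\ref{thm:lower} to randomized queries with bounded error, which the bound of \cite{DK} covers for larger space.

\end{document}
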